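\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathcal B}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\newcommand{\step}[1]{\medskip\noindent\underline{#1 step:}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{Nonuniqueness and entropy production for weak solutions of the Vlasov--Maxwell system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the classical (non-relativistic) Vlasov--Maxwell system on $\T^3\times\R^3$ in the class of weak solutions introduced by DiPerna and Lions. We prove that these solutions are not unique and need not conserve entropy. More precisely, we construct a smooth compactly supported density and a H\"older continuous electromagnetic field that are the initial datum of a continuum of bounded weak solutions. All these solutions conserve mass and energy. Their $L^p$ norms never exceed the initial ones and, for $1<p<\infty$, become strictly smaller.

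The proof uses the incoming radiation as a control. Each of a sequence of plane waves acts on resonant particles as a vertical shear, and these shears, alternated with the free drift, run through infinitely many scales in finite time.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{The model}

Let $\T=\R/2\pi\Z$. A collisionless plasma in a uniform neutralizing background is described by a density $f(t,x,v)\ge0$, with $(x,v)\in\T^3\times\R^3$, and by fields $E(t,x)$, $B(t,x)$ solving
\begin{equation}\label{eq:VM}
\begin{cases}
\p_tf+v\cdot\nabla_xf+(E+v\times B)\cdot\nabla_vf=0,\\
\p_tE=\curl B-j,\qquad \p_tB=-\curl E,\\
\dv E=\rho-\bar\rho,\qquad \dv B=0.
\end{cases}
\end{equation}
Here $\rho=\int f\,dv$, $j=\int vf\,dv$, and $\bar\rho$ is the mean of $\rho$. The first line is the Liouville equation of a charged particle. Smooth solutions therefore conserve every integral $\int\beta(f)$, in particular the $L^p$ norms and the entropy $-\int f\log f$. They also conserve the energy
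\[
\frac12\int|v|^2f\,dx\,dv+\frac12\int\big(|E|^2+|B|^2\big)\,dx .
\]

\begin{definition}[Weak solutions]
A \emph{weak solution} is a triple $(f,E,B)$, weakly continuous in time, that solves \eqref{eq:VM} in the sense of distributions, with $f\ge0$ bounded in $L^1\cap L^\infty$ and with bounded energy.
\end{definition}

DiPerna and Lions \cite{DL} proved that such solutions exist globally in time (they work on $\R^3$). Their compactness method gives neither uniqueness nor conservation of the integrals $\int\beta(f)$. To our knowledge both questions have remained open, in the whole space and in the periodic box; see the discussions in \cite{Rein,BBN}. We answer them within the following smaller class.

\begin{definition}[Admissible solutions]
A weak solution with initial density $f_0$ is \emph{admissible} if it conserves mass and energy and, at every time $t$,
\begin{equation}\label{eq:adm}
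\|f(t)\|_{L^p}\le\|f_0\|_{L^p}\quad(1\le p\le\infty),\qquad \int f(t)\log f(t)\le\int f_0\log f_0 .
\end{equation}
\end{definition}

\subsection{Nonuniqueness and entropy production}

Throughout the paper $T=10^{-3}$.

\begin{theorem}\label{thm:main}
There exist a nonnegative $f_0\in C_c^\infty(\R^3)$, depending only on $v$, and fields $E_0,B_0\in C^{1/400}(\T^3)$ with the following properties.
\begin{itemize}
\item[(i)] System \eqref{eq:VM} has a continuum of pairwise distinct admissible solutions on $[0,2T]$ with initial datum $(f_0,E_0,B_0)$. They are compactly supported in $v$ and have the same electromagnetic field.
\item[(ii)] For each of them and every $t\in[T,2T]$, the entropy inequality in \eqref{eq:adm} is strict, and so are the inequalities for $1<p<\infty$.
\end{itemize}
\end{theorem}

In particular, bounded weak solutions of finite energy need not be renormalized, and need not be transported by a measure-preserving flow.

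The theorem has two limits. First, the construction uses particles with $|v|>1$, which \eqref{eq:VM} allows and its relativistic version excludes. We prove nothing about the relativistic system. Second, our solutions do not depend on $x_3$, so they do not give examples of finite energy on $\R^3$.

\subsection{Proof strategy}

The starting point is an idea of Kazandjian, Pozzoli and Sigalotti \cite{KPS}. In their work on the control of Liouville equations, a short pulse of a potential acts as a vertical shear $(x,v)\mapsto(x,v-\nabla\phi(x))$. Such pulses, combined with the free drift, rearrange the cells of a fine mesh in arbitrarily short time, apart from thin layers. System \eqref{eq:VM} has no control, but we let the incoming radiation play this role.

A weak plane wave of wavelength $\ell$ and direction $\theta$ hardly affects a particle, except while $\theta\cdot v=1$. If a constant field drives the particle across this resonance, the wave acts as a vertical shear of wavelength $\ell$ (Lemma~\ref{lem:wave}). We superpose waves whose directions converge and whose wavelengths tend to zero, so that a particle meets infinitely many shears in finite time. Away from thin layers, each shear followed by the drift turns a separation at its own scale into a separation at the next larger scale (Lemma~\ref{lem:sep}). One family of waves is met from coarse to fine and mixes the density. A second family is met from fine to coarse and can unmix it.

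The main difficulty is the field generated by the plasma itself, which we cannot prescribe. For planar solutions we bound it in $H^{1/5}$, and we bound the velocity support, using no regularity of $f$ (Proposition~\ref{prop:apriori}). We then place consecutive shears at a time distance only slightly larger than $\sqrt\ell$. Over such short times a field in $H^{1/5}$ is negligible along most trajectories.

Finally, a planar field does not act on $v_3$. A solution of the linear planar equation, multiplied by an even function of $v_3$ with zero mean, carries neither charge nor current. It can thus be added to a solution of the nonlinear system.

\subsection{Some additional literature}

Eyink \cite{Eyink} argued that turbulent collisionless plasmas are described by weak solutions that produce entropy. In the opposite direction, Bardos, Besse and Nguyen \cite{BBN} gave fractional regularity conditions under which weak solutions of the relativistic system are renormalized. For that system the absence of resonances has a smoothing effect \cite{GS,BGP,JM}, and global regularity for smooth data has been announced in \cite{OAI}. For a prescribed bounded force, Champagnat and Jabin \cite{CJ} proved that the particle flow is well posed under $H^{3/4}$ regularity. The closest nonuniqueness result known to us is that of Li \cite{Li}. It concerns the Vlasov--Navier--Stokes system and leaves open the construction of non-renormalized densities.

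Several ingredients have well-known precedents. Cascades through infinitely many scales in finite time go back to Aizenman \cite{Aiz} and Depauw \cite{Dep}, and Elgindi and Liss \cite{EL} built them from alternating shears. Replacing a resonance crossing by a kick is classical in plasma physics \cite{Chi}. Our use of $v_3$ is a kinetic analogue of the two-and-a-half-dimensional ansatz for fluids, as in \cite{BDL}. Proposition~\ref{prop:apriori} combines the averaging argument of \cite{DL} with the decomposition of Seeger, Sogge and Stein \cite{SSS}.

\medskip

Section~\ref{sec:planar} contains the estimates for the planar system. Section~\ref{sec:shears} describes the action of the waves, and Section~\ref{sec:sep} the resulting separation of trajectories. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

\section{Some properties of the planar system}\label{sec:planar}

Until the last subsection, $(x,v)\in\T^2\times\R^2$. We consider fields $E=(E_1,E_2,0)$, $B=(0,0,B_3)$ and write
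\[
F=(E_1,E_2,B_3),\qquad L_vF=(E_1+v_2B_3,\ E_2-v_1B_3).
\]
Maxwell's equations become $\p_tF=\mathcal MF-(j,0)$, where
\[
\mathcal MF=(\p_2B_3,\ -\p_1B_3,\ \p_2E_1-\p_1E_2).
\]
We denote by $\B_r\subset\R^2$ the open ball of radius $r$ centered at $(1,1)$. The letter $C$, and the constants implicit in $O(\cdot)$, are absolute.

Fix $\psi\in C_c^\infty(\B_{1/4})$ with $0\le\psi\le1$ and $\psi=1$ on $\B_{1/5}$. Let $P_K=\chi(D/K)$, where $D=-\ii\nabla_x$ and $\chi\in C_c^\infty(\R^2)$ is a fixed even function equal to $1$ near $0$. Given a smooth solution $F^{\rm ext}$ of $\p_tF^{\rm ext}=\mathcal MF^{\rm ext}$, consider the regularized system
\begin{equation}\label{eq:reg}
\begin{cases}
\p_tf+v\cdot\nabla_xf+L_v(F^{\rm ext}+U)\cdot\nabla_vf=0,& f(0)=\e\psi,\\
\p_tU=\mathcal MU-(P_Kj,0),& U(0)=0.
\end{cases}
\end{equation}
Since $U$ has finitely many Fourier modes, Picard iteration gives a smooth solution. It is global, because $|V|$ grows at rate at most $|E|$ along a trajectory $(X,V)$, and $\|P_Kj\|_{L^\infty}\le C_K\int|v|f$. The flow preserves volume and $0\le f\le\e$.

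\begin{prop}\label{prop:apriori}
Assume that $|L_vF^{\rm ext}|\le2$ for $v\in\B_{1/2}$. If $\e$ is smaller than an absolute constant, the following holds on $[0,2T]$ for every $K\ge1$.
\begin{itemize}
\item[(i)] $\|U(t)\|_{H^{1/5}}+\|\p_tU(t)\|_{H^{-1}}\le C\e$.
\item[(ii)] $f=0$ for $v\notin\B_{3/10}$, and $f=\e$ for $v\in\B_{3/20}$.
\item[(iii)] A trajectory whose velocity is in $\B_{1/10}$ at some time has its velocity in $\B_{3/20}$ at all times.
\end{itemize}
\end{prop}

\begin{proof}
Let $T^*\le2T$ be the largest time such that all trajectories with $V(0)\in\B_{1/4}$ satisfy
\begin{equation}\label{eq:boot}
|V(t)-V(t')|\le|t-t'|^{1/2},\qquad t,t'\in[0,T^*].
\end{equation}
The fields are smooth, so $T^*>0$, and $T^*=2T$ will follow once we improve \eqref{eq:boot} by a factor $1/2$. Since $\sqrt{2T}<1/20$, these trajectories stay in $\B_{3/10}$, where $1.1\le|v|\le2$. We work on $[0,T^*]$.

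\step{First} Frequency decomposition. For dyadic $\lambda\ge1$, let $\theta$ run through about $\lambda^{1/2}$ equally spaced unit vectors. Consider the sectors on which $\theta\cdot\xi$ is comparable to $\lambda$ and $|\theta^\perp\cdot\xi|\le C\lambda^{1/2}$. We call a symbol $m$ \emph{adapted} if, on such a sector,
\[
|(\theta\cdot\nabla)^a(\theta^\perp\cdot\nabla)^bm|\le C_{ab}\,\lambda^{-a-b/2}.
\]
We use three standard facts \cite{SSS}, \cite[Ch.~IX, \S4]{Stein}.
\begin{itemize}
\item There is a partition of unity $\sum m_{\lambda,\theta}=1$ on $\Z^2\setminus\{0\}$ by adapted symbols supported in the sectors.
\item The function $|\xi|-\theta\cdot\xi$ is adapted.
\item An adapted symbol supported in a sector has a kernel with $L^1$ norm at most $C$ and $L^\infty$ norm at most $C\lambda^{3/2}$. This passes from $\R^2$ to $\T^2$ by periodization.
\end{itemize}
Consequently, functions $u_\theta$ with spectrum in the sectors satisfy, for $2\le q\le\infty$,
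\begin{equation}\label{eq:sectors}
\|u_\theta\|_{L^\infty}\le C\lambda^{\frac3{2q}}\|u_\theta\|_{L^q},\qquad
\Big\|\sum_\theta u_\theta\Big\|_{L^q}\le C\lambda^{\frac12-\frac1{2q}}\max_\theta\|u_\theta\|_{L^q}.
\end{equation}
The second inequality follows by interpolation between almost orthogonality in $L^2$ and the triangle inequality in $L^\infty$.

The symbol of $\mathcal M$ has eigenvalues $\ii\varsigma|\xi|$, $\varsigma\in\{-1,0,1\}$. Its spectral projectors $\Pi_\varsigma$ are smooth and homogeneous of degree $0$. Thus $U$ is the sum of its mean, which is $O(\e)$, and of the pieces $u=m_{\lambda,\theta}\Pi_\varsigma U$, given by
\begin{equation}\label{eq:duhamel}
u(t)=-\int_0^t\!\!\int e^{\ii\varsigma(t-t')|D|}\,m_{\lambda,\theta}\Pi_\varsigma P_K\big[(v,0)f(t',\cdot,v)\big]\,dv\,dt'.
\end{equation}
On each sector the propagator is a translation times an adapted multiplier.

\step{Second} Bounds on $U$. Set
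\[
\omega(v)=\varsigma+v\cdot\theta,\qquad \Omega(\xi,v)=\varsigma|\xi|+v\cdot\xi .
\]
Then $\Omega-\omega\,\theta\cdot\xi$ is $\lambda^{1/2}$ times an adapted symbol. Hence, for $|\omega|\ge C_0\lambda^{-1/2}$ with $C_0$ large, the symbols $\lambda\omega/\Omega$ and $\lambda\omega^2\nabla_v(1/\Omega)$ are adapted.

Split the $v$ integral in \eqref{eq:duhamel} with a smooth cutoff in $\lambda^{1/2}\omega$. The region $|\omega|\le2C_0\lambda^{-1/2}$ contributes $O(\e\lambda^{-1/2})$ in every $L^q$. In the other region we use the Vlasov equation in the form
\[
\ii\Omega\,e^{-\ii\varsigma t|\xi|}\hat f=-\p_t\big(e^{-\ii\varsigma t|\xi|}\hat f\big)-e^{-\ii\varsigma t|\xi|}\dv_v\widehat{fL_vF},\qquad F=F^{\rm ext}+U,
\]
and integrate by parts in $t$ and in $v$. Each resulting multiplier has $L^q$ norm at most $C/(\lambda\omega^2)$, whose integral over this region is $O(\lambda^{-1/2})$. Since $|fL_vF|\le C\e(1+|U|)$, we obtain
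\begin{equation}\label{eq:piece}
\|u(t)\|_{L^q}\le C\e\lambda^{-1/2}\Big(1+\sup_{[0,T^*]}\|U\|_{L^q}\Big).
\end{equation}
By \eqref{eq:sectors}, summing over $\theta$ replaces $\lambda^{-1/2}$ with $\lambda^{-1/(2q)}$. Taking $q=12$, summing over $\lambda$ and absorbing, we get $\|U\|_{L^{12}}\le C\e$ for small $\e$. Taking $q=2$ then gives $\|U\|_{H^{1/5}}\le C\e$. The bound on $\p_tU$ follows from \eqref{eq:reg}. Moreover, \eqref{eq:sectors} and \eqref{eq:piece} with $q=12$ give
\[
\|u\|_{L^\infty}\le M_\lambda:=C\e\lambda^{-3/8}.
\]

\step{Third} Velocity increments. Let $w=(\theta\cdot\nabla)^{-1}u$, so that $|w|\le CM_\lambda/\lambda$. Since $\p_tu=\ii\varsigma|D|u+O(\e)$, along a trajectory we have
\[
\frac d{dt}w(t,X(t))=\omega(V(t))\,u(t,X(t))+O(\lambda^{-1/2}M_\lambda).
\]
Let $J$ be an interval of length at most $\lambda^{-2/3}$, and let $V_0$ be a value of $V$ on $J$. By \eqref{eq:boot}, $|V-V_0|\le\lambda^{-1/3}$ on $J$. Integrating the last identity gives
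\[
\omega(V_0)\int_Ju\,dt=O(M_\lambda/\lambda).
\]
Sectors with $|\omega(V_0)|\ge\lambda^{-1/6}$ thus contribute $O(M_\lambda\lambda^{-5/6})$ each. Since $|V_0|\ge1.1$, the zeros of $\theta\mapsto\varsigma+V_0\cdot\theta$ are uniformly simple. So there are $O(\lambda^{1/3})$ other sectors, and each contributes at most $M_\lambda\lambda^{-2/3}$. Replacing $L_V$ with $L_{V_0}$ costs $O(M_\lambda/\lambda)$ per sector.

Let $U_\lambda$ be the sum of the pieces of frequency $\lambda$. We have shown that $|\int_JL_VU_\lambda\,dt|\le C\e\lambda^{1/8-5/6}$. For an arbitrary interval $I$, subdividing gives
\[
\Big|\int_IL_VU_\lambda\,dt\Big|\le C\e\lambda^{1/8}\min\big(|I|,\ \lambda^{-1/6}|I|+\lambda^{-5/6}\big)\le C\e\lambda^{-1/24}|I|^{1/2}.
\]
Summing over $\lambda$, we find
\[
|V(t)-V(t')|\le2|t-t'|+C\e|t-t'|^{1/2}\le\tfrac12|t-t'|^{1/2}.
\]
Hence $T^*=2T$ and (i) holds.

Finally, by \eqref{eq:boot} and connectedness, the image of $\T^2\times\B_{1/5}$ under the flow contains $\T^2\times\B_{3/20}$ at every time. Together with \eqref{eq:boot}, this gives (ii) and (iii).
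\end{proof}

\section{Vertical shears produced by plane waves}\label{sec:shears}

\subsection{The waves}

Let $\alpha=1/200$ and $\gamma=\alpha/5$. For $k\ge1$ define
\[
\xi_{\pm k}=\big(2^{k^3},\ \pm\lfloor2^{(1/2+\alpha)k^3}\rfloor\big),\qquad \ell_k=\frac1{|\xi_k|},\qquad \theta_{\pm k}=\ell_k\xi_{\pm k},\qquad \tau_k=\theta_k\cdot e_2,
\]
and, for $k\ge2$,
\[
\nu_k=4^k\,\frac{\ell_{k-1}}{\tau_{k-1}},\qquad a_k=\frac{\nu_k}{\sqrt{\ell_k}},\qquad \sigma_k=\ell_k^{(1-\alpha)/2}.
\]
For $n<0$, the numbers $\ell_n,\tau_n,a_n$ are those with index $|n|$. The $k$-th shear will have wavelength $\ell_k$ and amplitude of order $\nu_k$. It will be followed by a drift of duration about $\tau_{k-1}$.

When an index $k$ is fixed, $A\lessapprox B$ and $A=O^*(B)$ both mean $|A|\le2^{Ck^2}B$. Up to such factors,
\[
\ell_{k-1}\approx\ell_k,\qquad \tau_k\approx\ell_k^{1/2-\alpha},\qquad \nu_k\approx\ell_k^{1/2+\alpha},\qquad a_k\approx\ell_k^\alpha .
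\]
We only use waves with $|n|\ge k_0$, where $k_0$ is a large absolute constant. Any fixed positive power of $\ell_k$ then absorbs a factor $2^{Ck^2}$. The constant $\e$ is chosen small after $k_0$. All estimates are uniform in $K>k_0$.

Given phases $\phi_n$, put $y_n=\theta_n\cdot x-t$ and
\[
F_n=a_n\cos(y_n/\ell_n+\phi_n)\,(-\theta_{n,2},\ \theta_{n,1},\ 1).
\]
This field is periodic, solves $\p_tF_n=\mathcal MF_n$, and has a divergence-free electric part. Its force is
\[
W_n=L_vF_n=a_n\cos(y_n/\ell_n+\phi_n)\,(v_2-\theta_{n,2},\ \theta_{n,1}-v_1).
\]
The sum $\sum_{|n|\ge k_0}\|F_n\|_{C^{\alpha/2}_{t,x}}$ tends to $0$ as $k_0\to\infty$.

In this section and the next we study, on $[0,T]$, the system
\begin{equation}\label{eq:ode}
\dot X=V,\qquad \dot V=\mp e_1+\sum_{k_0\le|n|\le K}W_n+L_VU .
\end{equation}
The phases are arbitrary. The field $U$ is any smooth field for which conclusions (i) and (iii) of Proposition~\ref{prop:apriori} hold. We write $Z=(X,V)$, and $Z_{t\to t'}$ for the flow, which preserves volume. The volume of a set of trajectories is that of their initial points.

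We give the proofs for the upper sign. For the lower sign $V_1$ increases instead of decreasing. One then reflects the set $Q$ below across $v_1=1$, exchanges the waves $n$ and $-n$, and replaces $-\pi/4$ with $\pi/4$. The estimates are unchanged.

\subsection{Regular trajectories}

For $k>k_0$ write $U=U_k^\flat+U_k^\sharp$, where $U_k^\flat$ contains the frequencies $|\xi|\le\ell_k^{-1/8}$. By Proposition~\ref{prop:apriori}(i) and Bernstein's inequality,
\begin{equation}\label{eq:split}
|U_k^\flat|\le\ell_k^{-1/8},\qquad |\nabla_{t,x}U_k^\flat|\le\ell_k^{-1/4},\qquad \|U_k^\sharp(t)\|_{L^2}\le C\e\,\ell_k^{1/40}.
\end{equation}
Let $\Sigma_k=\{|v_1-1|\le4\tau_{k-1},\ |v_2-1|\le1/2\}$. For $k=k_0$ set instead $U_{k_0}^\flat=0$, $U_{k_0}^\sharp=U$ and $\Sigma_{k_0}=\B_{1/2}$. Finally, let
\[
Q=\{T/4\le v_1-1\le T/2,\ |v_2-1|\le T\}.
\]

\begin{definition}[Regular trajectories]
A trajectory with $V(0)\in Q$ is \emph{regular} if
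\[
\int_0^T\mathbf 1_{\Sigma_k}(V)\,|U_k^\sharp(t,X)|\,dt\le\ell_k^{1/2+2\alpha}\qquad\text{for all }k_0\le k\le K.
\]
\end{definition}

By volume preservation and Chebyshev's inequality, the trajectories with $V(0)\in Q$ that are not regular have volume at most
\begin{equation}\label{eq:irregular}
\frac{C\e}{\ell_{k_0}}+C\e\sum_{k>k_0}\tau_{k-1}\,\ell_k^{1/40-1/2-2\alpha}\le\frac{C\e}{\ell_{k_0}} .
\end{equation}
Here we used $1/40-3\alpha>0$.

On a regular trajectory $|\dot V+e_1|\le\ell_{k_0}^\gamma+C|U|$, so $V(t)$ is uniformly close to $V(0)-te_1$. In particular $|V_2-1|\le1/100$, and the first time $t_*$ at which $V_1=1$ lies in $[T/5,3T/5]$. Set
\[
I_{k_0}=[0,T],\qquad I_k=[t_*-3\tau_{k-1},\ t_*+3\tau_{k-1}]\quad(k>k_0).
\]

\begin{lemma}\label{lem:regular}
For every regular trajectory and every $k_0\le k\le K$, there is a vector $b_k$ with $|b_k+e_1|\le1/100$ such that
\begin{equation}\label{eq:acc}
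|\dot V-b_k|\le\ell_k^\gamma+C|U_k^\sharp|\quad\text{on }I_k,\qquad \int_{I_k}|U_k^\sharp(t,X)|\,dt\le\ell_k^{1/2+2\alpha}.
\end{equation}
\end{lemma}

\begin{proof}
For $k=k_0$ take $b_k=-e_1$. Assume the statement for $k-1$. On $I_k\subset I_{k-1}$ it gives $|V-V(t_*)|\le4\tau_{k-1}$. Hence $V\in\Sigma_k$ there, and the integral bound follows from regularity.

Let $b_k$ be the value at $t_*$ of $-e_1+\sum_nW_n+L_VU_k^\flat$. By the H\"older bound on the waves and \eqref{eq:split}, this quantity varies on $I_k$ by at most
\[
C\big(\tau_{k-1}^{\alpha/2}+\ell_k^{-1/4}\tau_{k-1}\big)\le\ell_k^\gamma .
\]
This proves \eqref{eq:acc}. Averaging the estimates for $k-1$ and $k$ over $I_k$ gives $|b_k-b_{k-1}|\le C\ell_{k-1}^\gamma$. The sum of these increments is below $1/100$ when $k_0$ is large.
\end{proof}

Along a regular trajectory,
\begin{equation}\label{eq:detuning}
\dot y_n=\theta_n\cdot V-1=V_1-1+\operatorname{sgn}(n)\,\tau_nV_2+O(\tau_n^2).
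\end{equation}
By \eqref{eq:acc}, for every $n$ and all $t<t'$ in $I_k$,
\begin{equation}\label{eq:monotone}
\tfrac12(t'-t)-C\ell_k^{1/2+2\alpha}\le\dot y_n(t)-\dot y_n(t')\le2(t'-t)+C\ell_k^{1/2+2\alpha}.
\end{equation}
Moreover, \eqref{eq:acc} and \eqref{eq:detuning} show that $\dot y_k$ vanishes in $I_k$. Its first zero $t_k$ there satisfies
\begin{equation}\label{eq:tk}
0.9\,\tau_k\le t_k-t_*\le1.1\,\tau_k .
\end{equation}
Thus the resonances with $k>0$ are met after $t_*$, in the order $K,K-1,\dots,k_0$.

\subsection{The shear produced by one wave}

For a regular trajectory, set
\[
A_k=-b_k\cdot e_1,\qquad \kappa_k=V_2(t_k)\sqrt{2\pi/A_k}\in[2,3],\qquad \varphi_k=\frac{y_k(t_k)}{\ell_k}+\phi_k-\frac\pi4 .
\]

\begin{lemma}\label{lem:wave}
Let $J\subset I_k$ be an interval. Along a regular trajectory the following holds.
\begin{itemize}
\item[(i)] If $|\dot y_n|\ge d\ge\sqrt{\ell_k}$ on $J$, then $|\int_JW_n\,dt|\le Ca_n\ell_n/d$.
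\item[(ii)] If $n\in\{k,k-1\}$, then $|\int_JW_n\,dt|\lessapprox\nu_k$.
\item[(iii)] If $J\supset[t_k-\sigma_k/2,\,t_k+\sigma_k/2]$, then
\[
\int_JW_k\,dt=\nu_k\big(\kappa_k\cos\varphi_k\;e_1+O(\ell_k^{\gamma/4})\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Write $\ell=\ell_k$.

\smallskip\noindent\underline{Proof of (i):} Integration by parts bounds the integral by
\[
Ca_n\ell_n\Big(\frac1d+\int_J\frac{|\dot V|}{\dot y_n^2}\,dt\Big).
\]
By \eqref{eq:monotone}, the set where $|\dot y_n|\le d'$ has length at most $Cd'$ whenever $d'\ge\sqrt\ell$. Hence $\int_J\dot y_n^{-2}\,dt\le C/d$. By \eqref{eq:acc}, the integral in the display is then at most $C/d+C\ell^{1/2+2\alpha}/d^2\le C/d$.

\smallskip\noindent\underline{Proof of (ii):} The times at which $|\dot y_n|<\sqrt\ell$ lie in an interval of length $C\sqrt\ell$. Use $|W_n|\le Ca_n$ on that interval and (i) on the rest of $J$.

\smallskip\noindent\underline{Proof of (iii):} Let $N=\ell^{-\gamma/4}$. By (i), the times with $|t-t_k|\ge N\sqrt\ell$ contribute $O(\nu_k/N)$. For the other times, \eqref{eq:acc} gives
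\[
y_k(t)=y_k(t_k)-\tfrac12A_k(t-t_k)^2+O(N^2\ell^{1+\gamma}),
\]
and the vector factor in $W_k$ is $V_2(t_k)e_1+O(\tau_k)$. Dropping these two error terms changes the integral by $O(\nu_kN^3\ell^\gamma)$. What remains is, up to $O(\nu_k/N)$, the Fresnel integral
\[
a_kV_2(t_k)\,e_1\int_\R\cos\Big(\frac{y_k(t_k)}\ell+\phi_k-\frac{A_kt^2}{2\ell}\Big)dt=\nu_k\kappa_k\cos\varphi_k\;e_1 .\qedhere
\]
\end{proof}

The shear in (iii) is degenerate where $\sin\varphi_k=0$. We discard thin layers around these phases. Call a regular trajectory \emph{good} if $|\sin\varphi_k|\ge2^{-k}$ for all $k_0\le k\le K$.

\begin{lemma}\label{lem:good}
The good trajectories have volume at least $\frac12\Vol(\T^2\times Q)$.
\end{lemma}

\begin{proof}
Let $\eta=2^{-k}$, and consider a regular trajectory with $|\sin\varphi_k|<\eta$. By \eqref{eq:monotone}, for $|t-t_k|\le\eta\sqrt{\ell_k}$ the point $(t,X,V)$ lies in the set
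\[
\big\{|\theta_k\cdot v-1|\le3\eta\sqrt{\ell_k},\quad|v_2-1|\le1/2,\quad|\sin(y_k/\ell_k+\phi_k-\pi/4)|\le2\eta\big\}.
\]
This subset of $[0,T]\times\T^2\times\R^2$ has measure at most $C\eta^2\sqrt{\ell_k}$. By volume preservation, such trajectories have volume at most $C\eta$. Summing over $k\ge k_0$ and adding \eqref{eq:irregular} proves the lemma for $k_0$ large and $\e$ small.
\end{proof}

\section{Separation of trajectories}\label{sec:sep}

\subsection{Pairs of trajectories}

Primes refer to a second trajectory $Z'$, and $\Delta X=X'-X$, $\Delta V=V'-V$. The number $\delta\in(0,1)$ below is an absolute constant, fixed in Proposition~\ref{prop:osc} before $k_0$ is chosen. Set $c_1=2^{-3k_0^2}\nu_{k_0}$.

\begin{lemma}\label{lem:sep}
For every good trajectory $Z$ there is $\varrho\in(0,\ell_K]$ with the following property. Let $Z'$ be a regular trajectory, and let $s_K$ be a time such that $t_K-s_K$ and $t_K'-s_K$ belong to $[\sigma_K,2\sigma_K]$. If
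\[
\Delta V(s_K)=0,\qquad \Delta X(s_K)=de_1,\qquad \delta\varrho\le|d|\le\varrho,
\]
then $|\Delta V_1(T)|\ge c_1$.
\end{lemma}

\begin{proof}
Put $s_k=t_k-\sigma_k$ for $k_0\le k<K$, and $s_{k_0-1}=T$. Let $J_k=[s_k,s_{k-1}]$.

Since $|t_K-t_K'|\le\sigma_K$, \eqref{eq:tk} gives $|t_*-t_*'|\le0.3\,\tau_K$. Hence $J_k\subset I_k\cap I_k'$, and $J_k$ starts at least $\tau_k/2$ after both $t_*$ and $t_*'$. By \eqref{eq:acc} and \eqref{eq:detuning}, both trajectories satisfy
\begin{equation}\label{eq:nonres}
|\dot y_n|\ge\tfrac14\max(\tau_k,\tau_n)\quad\text{on }J_k,\qquad n\notin\{k,k-1\}.
\end{equation}

Let $r_k=\Delta X_1(s_k)/\ell_k$. We prove by descending induction that, at time $s_k$,
\begin{equation}\label{eq:H}
2^{-2k^2}\le|r_k|\le4^{-k},\qquad |\Delta V_1|\le2|r_k|\frac{\ell_k}{\tau_k},\qquad |\Delta X_2|\le\ell_k,\qquad |\Delta V_2|\le\frac{\ell_k}{\tau_k}.
\end{equation}
In the first three steps we assume \eqref{eq:H} for one value of $k$, and write $\ell=\ell_k$, $\nu=\nu_k$ and $\mathsf V=\sup_{J_k}|\Delta V|$.

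\step{First} The nonresonant forces. We estimate their contributions to $\Delta V(t)-\Delta V(s_k)$ for $t\in J_k$.
\begin{itemize}
\item By \eqref{eq:acc}, the field $U_k^\sharp$ contributes $O(\ell^{1/2+2\alpha})=O^*(\nu\ell^\alpha)$.

\item Consider $U_k^\flat$ together with the waves for which $\ell_n\ge\ell^{1-3\alpha/2}$. These terms are absent if $k=k_0$. Their total force has Lipschitz constant $O(\ell^{-1/8})$ in $v$. Its Lipschitz constant in $x$ is $L\lessapprox\ell^{-(1-\alpha)(1-3\alpha/2)}$, so that $L|J_k|^2\lessapprox\ell^{\alpha/3}$. Since $|\Delta X|\le2\ell+|J_k|\mathsf V$, they contribute $O^*(\ell^{\alpha/3}(\nu+\mathsf V))$.

\item For the remaining waves with $n\notin\{k,k-1\}$, apply Lemma~\ref{lem:wave}(i) and \eqref{eq:nonres} to each trajectory separately. Those with $|n|\le k$ contribute
\[
O^*\big(\ell^{(1-3\alpha/2)(1/2+2\alpha)}\big)=O^*(\nu\ell^\gamma).
\]
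Those with $|n|>k$ contribute $O(a_k\ell/\tau_k)=O^*(\nu\ell^\alpha)$ in total.
\end{itemize}
By Lemma~\ref{lem:wave}(ii), the waves $k$ and $k-1$ contribute $O^*(\nu)$. Adding these bounds and absorbing the small multiple of $\mathsf V$, we get
\begin{equation}\label{eq:rough}
\mathsf V\lessapprox\nu .
\end{equation}

If $k>k_0$, then $|\dot y_{k-1}|\ge\sigma_{k-1}/3$ on $J_k$ by \eqref{eq:monotone}. By \eqref{eq:rough}, also $|\dot y'_{k-1}|\ge\sigma_{k-1}/4$. Lemma~\ref{lem:wave}(i) now improves the contribution of the wave $k-1$ to $O^*(\nu\ell^{\alpha/2})$. In conclusion, all forces other than $W_k$ together contribute $O^*(\nu\ell^\gamma)$.

\step{Second} The shear. We have $|\dot y_k'(t_k)|\le\mathsf V$, so \eqref{eq:monotone} gives $|t_k'-t_k|\lessapprox\nu$. It also gives $|\dot y_k'|\lessapprox\nu$ between these two times. Therefore
\[
y_k'(t_k')-y_k(t_k)=\theta_k\cdot\Delta X(t_k)+O^*(\nu^2)=\Delta X_1(s_k)+O^*(\tau_k\ell+\sigma_k\nu+\nu^2),
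\]
that is, $\varphi_k'-\varphi_k=r_k+O^*(\ell^{\alpha/2})$.

Integrating \eqref{eq:acc} over $J_k$ for both trajectories and using \eqref{eq:rough}, we get $|b_k-b_k'|\le C\ell^\gamma$. Hence $|\kappa_k-\kappa_k'|\le C\ell^\gamma$. By Lemma~\ref{lem:wave}(iii) and the first step, for $t\in J_k$ with $t\ge t_k+\sigma_k$,
\begin{equation}\label{eq:kick}
\Delta V(t)=\Delta V(s_k)+\nu\kappa_k\big(\cos(\varphi_k+r_k)-\cos\varphi_k\big)e_1+O^*(\nu\ell^{\gamma/4}).
\end{equation}
Recall that $|\sin\varphi_k|\ge2^{-k}$ and $2^{-2k^2}\le|r_k|\le4^{-k}$, and note that
\begin{equation}\label{eq:ratio}
\ell_k/\tau_k\le2^{-k^2}\,\ell_{k-1}/\tau_{k-1}\le2^{-k^2}\nu .
\end{equation}
The first component of \eqref{eq:kick} therefore reads
\begin{equation}\label{eq:kick1}
\Delta V_1(t)=-\nu\kappa_kr_k\sin\varphi_k\,\big(1+O(2^{-k})\big).
\end{equation}

\step{Third} The drift. Let $k>k_0$. On $[s_k,t_k+\sigma_k]$, $\Delta X$ changes by $O^*(\sigma_k\nu)=O^*(\ell^{1+\alpha/2})$. Integrating \eqref{eq:kick1} over the rest of $J_k$ and using $\nu\tau_{k-1}=4^k\ell_{k-1}$, we obtain
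\begin{equation}\label{eq:growth}
r_{k-1}=\Lambda_kr_k\big(1+O(2^{-k})\big),\qquad \Lambda_k=-4^k\kappa_k\sin\varphi_k\,\frac{s_{k-1}-t_k-\sigma_k}{\tau_{k-1}} .
\end{equation}
The last fraction lies in $[0.8,1.2]$, so $2^k\le|\Lambda_k|\le4^{k+1}$. The number $\Lambda_k$ depends only on $Z$.

Comparing \eqref{eq:kick1} with \eqref{eq:growth} gives the second inequality of \eqref{eq:H} for $k-1$. By \eqref{eq:kick} and \eqref{eq:ratio}, $|\Delta V_2|\le\ell_{k-1}/(10\tau_{k-1})$ on $[t_k+\sigma_k,s_{k-1}]$. This gives the last two inequalities.

\step{Fourth} Choice of $\varrho$. Set
\[
\varrho=\tfrac12\,4^{-k_0}\,\ell_K\prod_{n=k_0+1}^K|\Lambda_n|^{-1}.
\]
At $k=K$ the last three inequalities of \eqref{eq:H} hold trivially. If \eqref{eq:H} holds for all indices larger than $k$, then \eqref{eq:growth} gives
\[
|r_k|=\frac{|d|}{2\varrho}\,4^{-k_0}\prod_{n=k_0+1}^k|\Lambda_n|^{-1}\,\big(1+O(2^{-k_0})\big).
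\]
The bounds on $\Lambda_n$ and $d$ place this number in $[2^{-2k^2},4^{-k}]$, provided $k_0$ is large in terms of $\delta$. This completes the induction. Finally, \eqref{eq:kick1} with $k=k_0$ and $t=T$ gives $|\Delta V_1(T)|\ge c_1$.
\end{proof}

\subsection{Oscillations at small scales}

Fix $h\in C_c^\infty(\B_{1/10})$ with $|h|\le1$ and $h(v)=v_1-1$ on $\B_{1/20}$. Cut every circle $\{x_2,v\text{ constant}\}$ at the points $x_1\in(2\pi/K)\Z$, and call the pieces \emph{segments}. For a set $S$ and a function $H$, let $\mathbb E_SH$ be the function on $S$ obtained by averaging $H$ over the intersection of $S$ with each segment.

\begin{prop}\label{prop:osc}
There is $c>0$, independent of $K$, with the following property. For either sign in \eqref{eq:ode}, there are finitely many distinct times $t^m\in[0,T]$ and measurable sets $S_m\subset\T^2\times\B_{1/10}$ such that:
\begin{itemize}
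\item[(i)] no trajectory satisfies $Z(t^m)\in S_m$ for two values of $m$;
\item[(ii)] the functions
\[
H_m=h\circ Z_{t^m\to T},\qquad u_m=\mathbf 1_{S_m}\big(H_m-\mathbb E_{S_m}H_m\big)
\]
satisfy $\sum_m\|u_m\|_{L^2}^2\ge c$.
\end{itemize}
\end{prop}

\begin{proof}
Let $t^m=m\sigma_K$. Let $S_m$ be the set of points $Z(t^m)$, where $Z$ is good and $t_K-t^m\in(\sigma_K,2\sigma_K]$. Each good trajectory occurs for exactly one $m$. So (i) holds and, by Lemma~\ref{lem:good},
\[
\sum_m\Vol(S_m)\ge\tfrac12\Vol(\T^2\times Q).
\]
By \eqref{eq:monotone}, each $S_m$ lies in
\[
R=\{|\theta_K\cdot v-1|\le5\sigma_K,\ |v_2-1|\le1/2\}.
\]
The set $R$ is a union of segments, and $\sum_m\Vol(R)\le C$.

Fix $m$ and a segment $\mathcal I$, and let
\[
P=\{z\in\mathcal I\cap S_m:\ |u_m(z)|<c_1/2\}.
\]
The values of $H_m$ at two points of $P$ differ by less than $c_1$. Regular trajectories end with velocity in $\B_{1/20}$, so $H_m=V_1(T)-1$ on $S_m$. By Lemma~\ref{lem:sep}, no point of $P$ is at a distance between $\delta\varrho(z)$ and $\varrho(z)$ from a point $z\in P$. Thus $P$ fills at most a fraction $\delta$ of the open interval of radius $\varrho(z)$ centered at $z$.

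Every compact subset of $P$ is covered by finitely many of these intervals, with overlap at most two. Since $\varrho\le\ell_K\le|\mathcal I|$, it follows that $|P|\le6\delta|\mathcal I|$. Integrating over the segments in $R$ and summing over $m$, we get
\[
\sum_m\Vol\big(S_m\cap\{|u_m|<c_1/2\}\big)\le C\delta .
\]
Choose the absolute constant $\delta$ so that $C\delta\le\frac14\Vol(\T^2\times Q)$. Then (ii) holds with $c=c_1^2\Vol(\T^2\times Q)/16$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{The planar solution}

Fix $k_0$ and $\e$ as above. For $K>k_0$, let $(f^K,U^K)$ solve \eqref{eq:reg} with
\[
F^{\rm ext}=F^{{\rm ext},K}=(-1,0,0)+\sum_{k_0\le|n|\le K}F_n,\qquad\phi_n=0 .
\]
Proposition~\ref{prop:apriori} applies. By its conclusion (i) and the Arzel\`a--Ascoli theorem, along a subsequence
\[
F^K:=F^{{\rm ext},K}+U^K\longrightarrow F\qquad\text{in }C([0,2T];L^2).
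\]
Along a further subsequence, $f^K(t)$ converges weakly-$*$ to some $\bar f(t)$ for every $t$. The pair $(\bar f,F)$ is a weak solution of the planar system, and $\bar f$ satisfies Proposition~\ref{prop:apriori}(ii).

The initial field $F(0)=(-1,0,0)+\sum_{|n|\ge k_0}F_n(0)$ belongs to $C^{1/400}$. Gauss's law holds at $t=0$, and is propagated by conservation of charge.

\subsection{Two solutions of the linear equation}

We construct two bounded, weakly continuous solutions $g,\tilde g$ of
\begin{equation}\label{eq:linear}
\p_tg+v\cdot\nabla_xg+L_vF\cdot\nabla_vg=0
\end{equation}
that vanish for $v\notin\B_{3/20}$. Here $Z_{t\to t'}$ denotes the flow of $F^K$.

\step{First} Unmixing. Apply Proposition~\ref{prop:osc} with the upper sign on $[T,2T]$; the time shift only changes the phases. Define
\[
\tilde g^K(t)=\sum_{t^m\le t}u_m\circ Z_{t\to t^m}.
\]
The terms have disjoint supports, so $|\tilde g^K|\le2$. By Proposition~\ref{prop:apriori}(iii), $\tilde g^K$ vanishes for $v\notin\B_{3/20}$.

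The function $\tilde g^K$ solves the Vlasov equation with field $F^K$, except for jumps $u_m$ at the times $t^m$. Each $u_m$ has zero mean on every segment, and $\sum_m\Vol(S_m)\le C$. For a test function $\Phi$ we thus have
\begin{equation}\label{eq:null}
\sum_m\Big|\int u_m\Phi(t^m)\Big|\le\frac CK\|\nabla_x\Phi\|_{L^\infty}.
\end{equation}
Along a subsequence, $\tilde g^K(t)$ therefore converges weakly-$*$, for every $t$, to a weakly continuous solution $\tilde g$ of \eqref{eq:linear}. Moreover,
\[
\int\tilde g^K(2T)\,h=\sum_m\int u_mH_m=\sum_m\|u_m\|_{L^2}^2\ge c .
\]
Hence
\begin{equation}\label{eq:unmix}
|\tilde g|\le2,\qquad\tilde g(t)=0\ \text{ for }t\le T,\qquad\tilde g(2T)\ne0 .
\end{equation}

\step{Second} Mixing. The change of variables $(t,x,v)\mapsto(T-t,-x,v)$ turns the flow on $[0,T]$ into a system \eqref{eq:ode} with the lower sign and other phases. Applying Proposition~\ref{prop:osc} and changing variables back, we obtain new times $t^m\in[0,T]$ and sets $S_m$. They satisfy (i) and (ii) of that proposition with $H_m=h\circ Z_{t^m\to0}$.

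Let $g^K$ be transported by the flow from $g^K(0)=h$, except that at each time $t^m$ it is replaced on $S_m$ by $\mathbb E_{S_m}g^K$. By (i), $g^K=H_m$ on $S_m$ just before $t^m$. So the jump is $-u_m$, and $\|g^K\|_{L^2}^2$ drops by $\|u_m\|_{L^2}^2$. By Jensen's inequality, convex integrals of $g^K$ do not increase.

Using \eqref{eq:null} and weak lower semicontinuity, we obtain in the limit a solution $g$ of \eqref{eq:linear} with $g(0)=h$, $|g|\le1$ and
\begin{equation}\label{eq:mix}
\int\Gamma(g(t))\le\int\Gamma(h)\quad\text{for all }t,\qquad\|g(t)\|_{L^2}^2\le\|h\|_{L^2}^2-c\quad\text{for }t\ge T .
\end{equation}
Here $\Gamma$ is any continuous convex function on $[-1,1]$ with $\Gamma(0)=0$.

\subsection{Solutions in three dimensions}

Choose even functions $m_0,m_1,m_2\in C_c^\infty(\R)$ and a constant $c_0>0$ such that:
\begin{itemize}
\item $m_0\ge0$ and $\int m_0=1$;
\item $m_1$ and $m_2$ are nonzero and have zero mean;
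\item $m_0=2c_0$ on the support of $m_1$, and $m_0=c_0$ on the support of $m_2$;
\item $|m_1|\le c_0/2$ and $|m_2|\le c_0/4$.
\end{itemize}
For $\varkappa\in[-1,1]$ define, on $\T^3\times\R^3$,
\[
f_\varkappa=\bar f\,m_0(v_3)+\e\,g\,m_1(v_3)+\e\varkappa\,\tilde g\,m_2(v_3),
\]
where $\bar f,g,\tilde g$ are evaluated at $(t,x_1,x_2,v_1,v_2)$. Since $\bar f=\e$ wherever $g$ or $\tilde g$ is nonzero, $f_\varkappa\ge0$.

\step{First} The equations. The planar force does not depend on $(x_3,v_3)$ and has no third component. Hence $f_\varkappa$ solves the Vlasov equation. Its charge and its first two current components are those of $\bar f$, and $j_3=0$ by parity. So $f_\varkappa$ and $F$ form a weak solution of \eqref{eq:VM}.

Its initial density $f_0=\e(\psi m_0+hm_1)$ is smooth and does not depend on $x$ or on $\varkappa$. By \eqref{eq:unmix}, the solutions $f_\varkappa$ are pairwise distinct.

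The velocity support is compact, so we may test the Vlasov equation with $1$ and with $|v|^2/2$. This shows that mass is conserved and that the kinetic energy has derivative $\int E\cdot j$. Since $j$ is bounded, the $L^2$ identity for Maxwell's equations shows that the field energy has derivative $-\int E\cdot j$. Thus energy is conserved.

\step{Second} The inequalities. Let $\beta(z)=z^p$ with $1<p<\infty$, or $\beta(z)=z\log z$. For $i=1,2$ put
\[
\Gamma_i(a)=\int_\R\big(\beta(\e m_0+\e am_i)-\beta(\e m_0)\big)\,dv_3 .
\]
Since $m_1$ and $m_2$ have disjoint supports,
\begin{equation}\label{eq:casimir}
\frac1{2\pi}\int\beta(f_\varkappa)=\int\beta(\bar fm_0)+\int\Gamma_1(g)+\int\Gamma_2(\varkappa\tilde g).
\end{equation}
The first term on the right never exceeds its initial value, by weak lower semicontinuity. The same holds for the second, by \eqref{eq:mix}. The third vanishes for $t\le T$.

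It remains to treat $t\ge T$. Let $\mu>0$ be the minimum of $\beta''$ on $\e c_0[3/2,5/2]$. For every $\beta$ considered, $\beta''\le5\mu$ on $\e c_0[1/2,3/2]$. Also $\Gamma_2(0)=\Gamma_2'(0)=0$, because $m_2$ has zero mean and $m_0$ is constant on its support. Therefore
\[
\Gamma_1''\ge\e^2\mu\|m_1\|_{L^2}^2\ \text{ on }[-1,1],\qquad\Gamma_2(a)\le\tfrac52\e^2\mu\|m_2\|_{L^2}^2\,a^2\ \text{ on }[-2,2].
\]
Apply \eqref{eq:mix} to the convex function $\Gamma_1(a)-\frac12\e^2\mu\|m_1\|_{L^2}^2a^2$. We find that, for $t\ge T$, the right-hand side of \eqref{eq:casimir} lies below its initial value by at least
\[
\tfrac12\e^2\mu\Big(c\,\|m_1\|_{L^2}^2-5\varkappa^2\|m_2\|_{L^2}^2\sup_t\|\tilde g(t)\|_{L^2}^2\Big).
\]
This is positive for $|\varkappa|\le\varkappa_0$, where $\varkappa_0>0$ does not depend on $\beta$. The case $p=\infty$ of \eqref{eq:adm} follows by letting $p\to\infty$, and the case $p=1$ is conservation of mass.

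The solutions $f_\varkappa$ with $|\varkappa|\le\varkappa_0$ thus have all the properties stated in Theorem~\ref{thm:main}. \hfill$\square$

\end{document}
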